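\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[ruled,linesnumbered]{algorithm2e}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\tO}{\tilde{O}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\tw}{\tilde{w}}

\begin{document}

\title{Weighted $f$-Factors in General Graphs in $\tO(m\sqrt{n})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm for the maximum weight perfect $f$-factor problem on general graphs with $n$ vertices, $m$ edges and integer weights of magnitude at most $W$. Its expected running time is $m\sqrt{n}\cdot\log^{O(1)}(mW)$ for every $f$, and parallel edges are allowed. Up to logarithmic factors, the previous bounds were $mn^{2/3}$ for simple graphs [Duan, He and Zhang 2020] and $m\sqrt{f(V)}$ [Gabow 2023]. The new bound matches, up to such factors, the best scaling bound for ordinary weighted matching. The algorithm is combinatorial. It adds heavy-tailed noise to the weights in each scale, which lets most Edmonds searches ignore most of the edges.
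\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a loopless undirected graph with $n$ vertices and $m$ edges, where parallel edges are allowed and counted separately. Each edge has an integer weight $\omega(e)$ with $|\omega(e)|\le W$. Given $f:V\to\mathbb{N}_+$, a \emph{perfect $f$-factor} is a set $F\subseteq E$ with $\deg_F(v)=f(v)$ for all $v$. We look for one of maximum weight. Write $f(V)=\sum_v f(v)$, and let $\tO(\cdot)$ hide factors polynomial in $\log(mW)$.

The primal-dual method solves this problem in $\tO(mf(V))$ time \cite{gabow18}, or with one min-cost flow followed by $O(n)$ searches \cite{anstee}. An algebraic algorithm takes $\tO(Wf(V)^{2.373})$ time \cite{gs}. Duan, He and Zhang \cite{dhz} obtained $\tO(mn^{2/3})$ for simple graphs, and Gabow \cite{gabow-scaling} obtained $\tO(m\sqrt{f(V)})$ for multigraphs. When $f(V)=\Theta(m)$, the best bound for simple graphs is therefore $\tO(m\min\{n^{2/3},m^{1/2}\})$, whereas ordinary matching ($f\equiv 1$) takes $\tO(m\sqrt n)$ time \cite{gt91,dps}. Two special cases are now much faster. The bipartite case takes $\tO(m\sqrt n)$ time \cite{ls}, and even $m^{1+o(1)}\log W$ time \cite{ckl}, by interior point methods. For the unweighted case, recent preprints give $n^{2+o(1)}$ time \cite{llz} and $m^{1+o(1)}$ time \cite{openai}. None of these results covers weights and odd cycles together.

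We close the polynomial gap between weighted $f$-factors and weighted matching.

\begin{theorem}\label{main}
If $G$ has a perfect $f$-factor, then a Las Vegas algorithm finds one of maximum weight in $\tO(m\sqrt n)$ expected time.
\end{theorem}

The same bound holds for degree constraints $l(v)\le\deg_F(v)\le f(v)$, which include $f$-matchings and $f$-edge covers. To see this, assume $f(v)\le \deg(v)$, take two copies of $G$, and join the two copies of each $v$ by $f(v)-l(v)$ edges of weight zero.

Unlike the algorithm of \cite{dhz}, ours is randomized, and its dependence on $\log W$ is polynomial rather than linear. The natural final goal is $m^{1+o(1)}\log W$ time, and we do not reach it. Any polynomial improvement of Theorem~\ref{main} would also improve the scaling bound for ordinary weighted matching.

\subsection{Technical overview}
Call a unit of violation of a degree constraint a \emph{token}. A scale with unit $\mu$ starts with a duality gap of $\tO(m\mu)$. About $\sqrt n$ blocking steps leave $\tO(m/\sqrt n)$ tokens, and the last $\tO(\sqrt n)$ tokens can be postponed to the end of the algorithm. We remove the tokens in between by one search per pair, and we run each search on a small subgraph. This division of work is the one Li \cite{li} used for maximum flow, building on the sampling of Karger and Levine \cite{kl}. Li, Li and Zhang \cite{llz} extended the sampling to unweighted matching. Those algorithms preserve reachability. We have to preserve exact shortest augmenting trails while the duals move, and we select the subgraphs in a different way.

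\subparagraph*{No blossoms}
An edge of slack $r$ cannot become tight soon if its ends are joined by many disjoint residual paths of much smaller slack. Certificates made of many disjoint short paths are familiar from undirected sparsification \cite{kx}, but a directed residual graph need not contain them. We create them by adding independent noise $\xi_e$ to the weights, with $\Pr[|\xi_e|>r]\approx\mu/(\mu+r)$. This imitates a logarithmic barrier, and its total size is only $\tO(m\mu)$.

Fix the duals. An edge whose slack is at most about $r$ had a fair chance to land just above tightness or just below it, and so to be a cheap residual arc in either direction. Only $2^{\tO(n)}$ dual solutions need to be considered, so for all of them at once the cheap arcs cross every large cut in both directions. A low-diameter decomposition then finds certificates for most edges. A portion of the computation that has a $2^{-i}$ fraction of the augmentations and of the dual adjustments can spend only a $4^{-i}$ fraction of the gap. We show that it needs only $\tO(m\sqrt n/2^i+n)$ edges.

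\subparagraph*{Handling blossoms}
A residual path may enter a new blossom through its base, and then it does not bound the duals. Three edge-disjoint paths in each direction, taken in a random bipartite subgraph, overcome this.

For blossoms inherited from the previous scale we follow Duan, Pettie and Su \cite{dps}: large ones are discarded and small ones are rebuilt locally. In \cite{dhz}, rebuilding a blossom on $\tau$ vertices may take $\Theta(\tau^2)$ searches. We first solve a fractional relaxation inside it, as in Anstee's method \cite{anstee}, so that $\tau$ searches suffice. This allows $\tau\approx\sqrt n$.

\subsection{Structure of our paper}
Section~\ref{sec:prelim} introduces blossoms, duals and the search routines that we cite. Section~\ref{sec:algo} presents the algorithm and proves it correct. Section~\ref{sec:time} shows how to run its searches on sparse subgraphs and bounds the running time.

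\section{Preliminaries}\label{sec:prelim}
\paragraph*{Notations}
Let $\delta(B)$ be the set of edges with exactly one end in $B$, and let $\delta_F(B)=\delta(B)\cap F$. Edges of $F$ are \emph{matched}. We allow arbitrary edge sets $F$, and put $d_F(v)=f(v)-\deg_F(v)$. The vertex $v$ holds $|d_F(v)|$ \textbf{tokens}. They are \emph{deficit} tokens if $d_F(v)>0$ and \emph{surplus} tokens if $d_F(v)<0$. Their total number $k(F)$ is at most twice the number of edges.

Let $\lambda\ge C\log(2mW)$, for a large constant $C$, and then $\tau$ and $M$, be the least powers of two satisfying this inequality and
\[
\tau^2\ge n(1+2\lambda^2),\qquad M\ge m+16\lambda\tau^2 .
\]
Thus $\tau=\tO(\sqrt n)$ and $M=\tO(m)$.

\paragraph*{Subdivisions}
To \emph{subdivide} $e=(u,v)$, replace it by a path $u,a,b,v$ with $f(a)=f(b)=1$. The first edge inherits the weight of $e$, and the other two get weight zero. An edge set is lifted by matching the two outer edges if $e$ was matched, and the middle edge otherwise. Lifting preserves weights and tokens, and it is a bijection on perfect $f$-factors.

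The algorithm works on a repeated subdivision of $G$ with at most $\tau^2$ vertices and $M$ edges. We lift edge sets and weight functions without further mention. An edge of $G$ that has never been subdivided is \textbf{plain}. The current weights, which are perturbations of $\omega$, are denoted by $w$.

\paragraph*{Blossoms}
We use the mature blossoms of \cite{gabow18,hp}, with tokens of both signs.

\begin{defn}
A \emph{blossom} $B$ is the union of disjoint children $B_0,\dots,B_{l-1}$, $l\ge2$, each a vertex or a blossom, with distinct \emph{cycle edges} $e_i$ joining $B_i$ to $B_{i+1 \bmod l}$. Its \emph{base} $\eta(B)$ is an edge of $\delta(B)$ or a token in $B$, and $B$ holds no other token. Moreover:
\begin{enumerate}
\item Let $i\ne0$. If $B_i$ is a vertex, exactly one of $e_{i-1},e_i$ is matched. Otherwise $\eta(B_i)\in\{e_{i-1},e_i\}$.
\item If $B_0$ is a blossom, then $\eta(B)=\eta(B_0)$. Otherwise $e_0,e_{l-1}$ are both matched or both unmatched, and $\eta(B)$ is an edge or token at $B_0$ of the opposite type. Here deficit tokens count as matched and surplus tokens as unmatched.
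\end{enumerate}
\end{defn}

Let $I(B)=\delta_F(B)\oplus\{\eta(B)\}$ if $\eta(B)$ is an edge, and $I(B)=\delta_F(B)$ otherwise. Counting degrees shows that $f(B)+|I(B)|$ is odd. An edge leaving two nested blossoms is the base of both or of neither.

Descending through first children from $B$ ends at a vertex, and blossoms that lead to the same vertex have the same base. If that base is an edge, the vertex has degree at least three and so belongs to $G$. Hence at most $n$ edges are bases. A blossom is \textbf{large} if it has more than $\tau$ vertices. It is a \emph{root} blossom if no other blossom contains it.

\paragraph*{Complementary slackness}
A \emph{dual solution} consists of vertex values $y(v)$ and a laminar family $\Omega$. Each $B\in\Omega$ has a value $z(B)\ge0$ and a set $I(B)\subseteq\delta(B)$ with $f(B)+|I(B)|$ odd. For $e=(u,v)$ define
\[
\rho(e)=y(u)+y(v)-w(e),\qquad
\bar\rho(e)=\rho(e)-\sum_{B:\,e\in\delta(B)\setminus I(B)}z(B)+\sum_{B:\,e\in I(B)}z(B).
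\]
Put $Z(v)=\sum_{B\ni v}z(B)$ and $Z(e)=\sum_{B:\,e\in\delta(B)}z(B)$. The \textbf{prices} of a deficit token and of a surplus token at $v$ are
\[
p^+(v)=y(v)-Z(v),\qquad p^-(v)=-y(v)-Z(v).
\]
For an edge set $F'$, let $\val(F')$ be $w(F')$ plus the prices of all its tokens. With $x_+=\max\{x,0\}$, define
\[
D=\sum_v f(v)y(v)+\sum_e(-\bar\rho(e))_+ +\sum_B z(B)(|I(B)|-1),\qquad \gap(F')=D-\val(F').
\]
Expanding the definitions gives
\begin{equation}\label{eq:gap}
\gap(F')=\sum_{e\in F'}\bar\rho(e)_+ +\sum_{e\notin F'}(-\bar\rho(e))_+
+\sum_B z(B)\Big(|\delta_{F'}(B)\oplus I(B)|+\sum_{v\in B}|d_{F'}(v)|-1\Big).
\end{equation}
Each expression in large parentheses is even and at least $-1$. Therefore $\gap(F')\ge0$.

\begin{defn}
A \textbf{state} is an edge set $F$ with a dual solution whose sets are blossoms of $F$, closed under taking sub-blossoms, such that $\bar\rho\le0$ on $F$, $\bar\rho\ge0$ outside $F$, and $\bar\rho=0$ on cycle edges. Its \textbf{large mass} is the sum of $z(B)$ over large blossoms.
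\end{defn}

In a state $\gap(F)=0$, so $F$ maximizes $\val$. Put $\operatorname{sg}(e)=-1$ for $e\in F$ and $\operatorname{sg}(e)=1$ otherwise. The sign conditions then read
\begin{equation}\label{eq:cs}
\operatorname{sg}(e)\rho(e)\ \ge\ Z(e)-2\sum_{B:\,\eta(B)=e}z(B).
\end{equation}
In particular, $|\rho(e)|\ge Z(e)$ unless $e$ is a base.

\subsection{Edmonds search}
A \textbf{run} is an evolution of states in continuous time, with fixed weights, that has the following properties.
\begin{enumerate}
\item Among the duals, only $y$ on vertices outside blossoms and $z$ on root blossoms change, each at rate at most $1$. Blossoms appear and disappear only with $z=0$.
\item The price of every token falls at rate $1$.
\item $F$ changes only by augmentations, each of which removes two tokens and creates none.
\end{enumerate}
In a run every price changes at rate at most $1$, and the large mass grows at rate at most $\tau$. We use two known routines.

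\begin{lemma}[{\cite{gabow18}; see also \cite[Section 2.1]{dhz}}]\label{search}
Given a state, each of the following takes time near-linear in the size of the graph.
\begin{enumerate}[(a)]
\item Perform a run until its first augmentation or a given time limit, whichever comes first.
\item Given floors $\bar p^\pm\le p^\pm$, call a token \emph{settled} if its price equals its floor. If some token is unsettled, compute a state with fewer unsettled tokens whose prices still respect the floors.
\end{enumerate}
If weights, floors and duals start as multiples of $\gamma$, and time limits are multiples of $\gamma/2$, then repeated use of (a), or of (b), keeps the duals multiples of $\gamma/2$.
\end{lemma}

\begin{lemma}[{\cite{hp,gabow-blocking}; see also \cite[Section 2.1.1]{dhz}}]\label{block}
Given a state without large blossoms and a power of two $\eps$, a procedure $\mathsf{Block}(\eps)$ computes a new state in $\tO(M\tau)$ time, with these properties. Each weight changes by $O(\eps)$, and all weights and duals become multiples of $\eps$. No token is created. Each price changes by at most $\tau\eps+O(\eps)$, and the price of each remaining token falls by at least $\tau\eps-O(\eps)$. The large mass is at most $\tau^2\eps$.
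\end{lemma}

We explain how these statements follow from the cited ones, whose $y$ and $z$ are our $p^+$ and $2z$.

The cited algorithms have only deficit tokens. To represent a surplus token at $u$, raise $f(u)$ by one and attach a pendant vertex $u'$ with $f(u')=1$ by an eligible unmatched edge. (For Lemma~\ref{search}, eligible means $\bar\rho=0$, and two pendants per vertex suffice.) While $u'$ is unsaturated the edge stays eligible, so $p^-(u)$ moves with $p^+(u')$. At each dual adjustment this edge is the base of every blossom containing $u$, since otherwise it would complete an augmenting trail. Once matched, it stays matched and is the base of no blossom. The pendants can therefore be deleted afterwards. Root blossoms with $z=0$ are dissolved before and after each call.

For Lemma~\ref{search}(b), join each $v$ to two new vertices with $y=0$. The first holds a deficit token and is joined by an unmatched edge of weight $\bar p^+(v)$. The second holds a surplus token and is joined by a matched edge of weight $-\bar p^-(v)$, with $f(v)$ raised by one. The sign conditions on these edges say exactly that the floors are respected. Search from the unsettled tokens only. Such a search ends at the first augmenting trail to any token, and it never raises the price of a token. If the trail ends at a new vertex, deleting the new vertices leaves a settled token at $v$. The statement about $\gamma/2$ is the usual parity argument, since the searching tokens keep prices congruent modulo $\gamma$.

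For Lemma~\ref{block}, round every $y(v)$ and every sum $\sum_{B'\supseteq B}z(B')$ down to a multiple of $2\eps$. Each $\bar\rho(e)$ changes by $O(\eps)$, so moving each weight by $O(\eps)$, to a multiple of $2\eps$, restores a state. Then perform $\tau$ iterations of the approximate search of \cite{hp}. An iteration takes near-linear time, augments along a blocking set of trails, and adjusts the duals as a run of duration $\eps$ does. It keeps $\bar\rho\le0$ on matched edges, $\bar\rho\ge-2\eps$ on unmatched edges, and both inequalities on cycle edges. A last change of at most $2\eps$ in each weight gives a state.

\begin{lemma}\label{progress}
Let a run of duration $t$ with $g$ augmentations lead from a state $\St_0$ to a state $\St_1$. Subscripts refer to these states.
\begin{enumerate}[(a)]
\item For every $F'$, $\gap_1(F')\le\gap_0(F')-t\,(k(F_1)-k(F'))$. The same holds for $\mathsf{Block}(\eps)$, with $t=\tau\eps$ and an additional term $O(M\eps)$.
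\item $\sum_{e\in F_0\oplus F_1}|\bar\rho_0(e)|\le 2gt$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $D_1=\val_1(F_1)=\val_0(F_1)-tk(F_1)\le D_0-tk(F_1)$ and $\val_1(F')\ge\val_0(F')-tk(F')$. Subtracting gives (a). For $\mathsf{Block}$, the errors in weights and prices add $O(M\eps)$.

By \eqref{eq:gap}, the sum in (b) is at most
\[
\gap_0(F_1)+\gap_1(F_0)=\big(\val_0(F_0)-\val_1(F_0)\big)-\big(\val_0(F_1)-\val_1(F_1)\big).
\]
This is the total fall in price of the $2g$ removed tokens, which is at most $2gt$.
\end{proof}

\section{The Scaling Algorithm}\label{sec:algo}
The subroutine $\mathsf{Restart}(w^*)$ turns a state for the weights $w$ into a state for new weights $w^*$. In its first three steps it only edits the dual solution and the graph.
\begin{enumerate}
\item Delete the large blossoms from $\Omega$. The maximal remaining blossoms, and the vertices in none of them, are the \emph{pieces}.
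\item Subdivide every edge between two pieces that was the base of some blossom, large or not. The outer edges inherit membership in the sets $I(B)$. The new vertices are pieces, and their $y$ values are chosen so that $\bar\rho=0$ on both outer edges.
\item For each vertex $u$ in turn, lower the $z$ values of blossoms containing $u$ by a total of $\min\{\Delta(u),Z(u)\}$, where $\Delta(u)=\max_{e\ni u}|w^*(e)-w(e)|$. Then set $w\leftarrow w^*$. Let $\bar p^\pm$ be the resulting prices.
\item Match an edge between two pieces if and only if $\rho<0$ on it. With these edges fixed, compute inside each piece a new state that respects the floors $\bar p^\pm$ and has only settled tokens.
\end{enumerate}

Algorithm~\ref{scaling} is the whole algorithm. In a scale with unit $\mu$, let $\eps_*=\mu/M^4$. The \textbf{noise} $\xi_e$ of an edge of $G$ takes each multiple $x$ of $\eps_*$ with probability
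\[
\phi(x)=\frac{c}{(\mu+|x|)^2},\qquad c=\Theta(\mu\eps_*).
\]
With probability at least $3/4$ all $m$ noises are $O(m\mu)$, and the mean of $|\xi_e|$ truncated at that value is $O(\mu\log 2m)$. By Markov's inequality, each draw in line~\ref{l:noise} is accepted with probability at least $1/2$.

\begin{algorithm}
\caption{$\mathsf{Scaling}(G,\omega,f)$}\label{scaling}
$w\leftarrow\omega$, $y\leftarrow0$, $\Omega\leftarrow\emptyset$, $F\leftarrow\{e:\omega(e)>0\}$\;
$\mu\leftarrow$ the least power of two that is at least $W$\;
\Repeat{$\Gamma<1$}{
 $\Gamma\leftarrow\lambda M\mu$\;
 draw independent noises until $\|\xi\|_1\le\Gamma/100$, and put $\tw\leftarrow\omega+\xi$\nllabel{l:noise}\;
 \For{$\eps=\mu,\mu/2,\dots,\eps_*$}{
  $\mathsf{Restart}(\tw)$, then $\mathsf{Block}(\eps)$\;
 }
 perform a run of duration $L=\Gamma/(16\tau)$, as described in Section~\ref{sec:time}\nllabel{l:run}\;
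 $\mu\leftarrow\mu/2$\;
}
apply Lemma~\ref{search}(a) to the whole graph until no token is left\nllabel{l:final}\;
\end{algorithm}

There are at most $\lambda$ scales, each with at most $\lambda$ restarts. A restart adds at most $2n$ vertices and $2n$ edges, so the bounds $\tau^2$ and $M$ hold throughout.

\subsection{Correctness}
\begin{lemma}\label{restart}
$\mathsf{Restart}(w^*)$ takes $\tO(M\tau)$ time and returns a state without large blossoms. For every $F'$, it raises $\gap(F')$ by at most the old large mass plus $3\|w^*-w\|_1$.
\end{lemma}
\begin{proof}
Lowering some $z(B)$ by $x$ raises the second sum in $D$ by at most $x|I(B)|$ and lowers the third by $x(|I(B)|-1)$. It lowers no price. So it raises $\gap(F')$ by at most $x$. In Step 2 the middle edge gets the value $-\bar\rho(e)$ and the opposite matching status, so \eqref{eq:gap} is unchanged. Changing a weight by $x$ changes \eqref{eq:gap} by at most $|x|$. Since $\sum_u\Delta(u)\le2\|w^*-w\|_1$, Steps 1--3 stay within the claimed increase.

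We claim that after Step 3 every edge $e=(u,v)$ between pieces satisfies
\begin{equation}\label{eq:decided}
|\rho(e)|\ge Z(u)+Z(v).
\end{equation}
This holds after Step 2, by \eqref{eq:cs} for unsubdivided edges and by construction for the new ones. If $Z(u)=Z(v)=0$ after Step 3, there is nothing to prove. Otherwise $Z(u)+Z(v)$ has dropped by at least $|w^*(e)-w(e)|$, which proves the claim.

Step 4 can only shrink each interval $[y(v)-Z(v),\,y(v)+Z(v)]$, and it makes no edge between pieces a base. By \eqref{eq:decided} these edges satisfy the sign conditions, so the result is a state. Its edge set $F$ has the same value under the new prices as under $\bar p^\pm$, because its tokens are settled. Hence the new $D$ is at most the $D$ before Step 4. No price has dropped, so Step 4 does not raise $\gap(F')$.

It remains to implement Step 4 on a piece $P$. Let $f'$ be $f$ minus the degrees in the fixed matched edges. Maximize
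\[
\sum_e w(e)x_e+\sum_v\big(\bar p^+(v)d^+_v+\bar p^-(v)d^-_v\big)
\]
over $0\le x\le1$ on the edges inside $P$ and $d^\pm\ge0$, subject to $x(\delta(v))+d^+_v-d^-_v=f'(v)$. The optimum is finite because $\bar p^++\bar p^-\le0$. This is a min-cost flow problem on the bipartite double cover of $P$, so cost scaling \cite{gt90} solves it in $\tO(\tau)$ time per edge and vertex. We obtain a half-integral $x$ and complementary duals $y$ with $y\ge\bar p^+$ and $-y\ge\bar p^-$.

The edges with $x_e=1/2$ have $\rho=0$. Round them alternately up and down along an Euler decomposition, changing each degree by at most one. This gives a state without blossoms and with at most one unsettled token per vertex. At most $\tau$ applications of Lemma~\ref{search}(b) inside $P$ finish the step. All new blossoms lie inside pieces, so none is large.
\end{proof}

\begin{lemma}\label{scale}
At the end of the $i$-th scale, $\|w-\omega\|_1\le\Gamma/50$, the large mass is at most $\Gamma/8$, and $k(F)\le16i\tau$. The run in line~\ref{l:run} starts with $O(\lambda M/\tau)$ tokens, and at each time $t\in(0,L]$ it has at most $(\lambda+1)\Gamma/t$ tokens.
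\end{lemma}
\begin{proof}
We use induction on $i$. Let $F^\circ$ be the edge set at the end of the previous scale, or any perfect $f$-factor if $i=1$. Then $k(F^\circ)\le16(i-1)\tau\le M/\tau$.

For $i>1$, the set $F^\circ$ starts with gap zero, and the previous scale had parameter $2\Gamma$. By Lemma~\ref{restart}, after the first restart
\[
\gap(F^\circ)\le \frac{2\Gamma}{8}+3\Big(\frac{2\Gamma}{50}+\frac{\Gamma}{100}\Big)=0.4\,\Gamma .
\]
For $i=1$ the initial gap is at most $mW\le M\mu$, and the same bound holds.

By Lemma~\ref{progress}(a), each $\mathsf{Block}(\eps)$ adds $O(M\eps)$ to this gap. By Lemmas~\ref{block} and~\ref{restart}, so does the restart after it. These terms sum to $O(M\mu)\le\Gamma/2$. Thus $\gap(F^\circ)\le\Gamma$ throughout the inner loop and at the start of the run.

Gaps are nonnegative, so by Lemma~\ref{progress}(a) the first $\mathsf{Block}$ leaves at most $k(F^\circ)+(\Gamma+O(M\mu))/(\tau\mu)=O(\lambda M/\tau)$ tokens. For each later call, take $F'$ to be the output of the previous call. Its gap is $O(M\eps)$ after the restart, so the call leaves at most $k(F')+O(M/\tau)$ tokens. Hence the run starts with $O(\lambda M/\tau)$ tokens.

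At time $t$ of the run, the same lemma gives $k(F)\le k(F^\circ)+\Gamma/t$. This is at most $(\lambda+1)\Gamma/t$ for $t\le L$, and at most $16i\tau$ for $t=L$. Finally, the large mass is at most $\tau^2\eps_*+\tau L\le\Gamma/8$, and $\|w-\omega\|_1\le\Gamma/100+O(M\eps_*)\le\Gamma/50$.
\end{proof}

\begin{lemma}\label{correct}
Algorithm~\ref{scaling} returns a maximum weight perfect $f$-factor.
\end{lemma}
\begin{proof}
By Lemma~\ref{progress}(a), a run that still has tokens cannot last longer than the gap of a perfect $f$-factor. So line~\ref{l:final} terminates. Its final state has no tokens, so $F$ is a perfect $f$-factor that is optimal for $w$. Since $\|w-\omega\|_1<1$ and $\omega$ is integral, $F$ is optimal for $\omega$.
\end{proof}

All numbers have $\tO(1)$ bits. Indeed, restarts only shrink the intervals of existing vertices, new vertices get duals bounded by a weight plus the duals of a neighbor, and all runs have polynomially bounded duration. Each restart adds $O(1)$ bits of precision, and each $\mathsf{Block}$ rounds again.

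\section{Running Time Analysis}\label{sec:time}
The only step that is not yet fast enough is line~\ref{l:run}.

\begin{lemma}\label{bottleneck}
There is a randomized procedure for line~\ref{l:run} that makes an error with probability at most $1/(10\lambda)$, taken over its own choices and the noise. Its expected time until completion or the first error is $\tO(M\tau)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
All restarts and calls to $\mathsf{Block}$ together take $\tO(M\tau)$ time. By Lemma~\ref{scale}, line~\ref{l:final} makes $O(\lambda\tau)$ searches, which also take $\tO(M\tau)$ time. By Lemma~\ref{bottleneck} and Markov's inequality, the algorithm finishes without error within $\tO(M\tau)=\tO(m\sqrt n)$ time with probability at least $4/5$.

Stop it at that time bound. Check in near-linear time that the output is a state without tokens, for weights with $\|w-\omega\|_1<1$. Repeat if the check fails. The proof of Lemma~\ref{correct} shows that an output that passes the check is optimal.
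\end{proof}

We now prove Lemma~\ref{bottleneck}. Fix a scale. During its run, $|w(e)-\tw(e)|=O(\eps_*)$ for every edge.

\subsection{Some basic tools}
The first tool says that a few residual paths control both kinds of dual variables.

\begin{lemma}\label{rigid}
Let $\St_0$ and $\St_1$ be states for the same weights, and color the vertices by $\chi$ with values $\pm1$. Orient each bichromatic edge from $+1$ to $-1$ if it is unmatched in $\St_0$, and from $-1$ to $+1$ otherwise. Let $e=(u,v)$ be bichromatic.

Suppose that there are three edge-disjoint directed paths from $u$ to $v$, and three from $v$ to $u$, each with at most $h$ edges. Suppose that all their edges have $|\rho_0|\le3s$ and lie outside $F_0\oplus F_1$. Then
\[
3|\rho_1(e)-\rho_0(e)|+Z_1(e)\le9hs .
\]
\end{lemma}
\begin{proof}
Put $\pi(x)=\chi(x)(y_1(x)-y_0(x))$. On a path edge oriented from $x$ to $x'$ we have $\operatorname{sg}\cdot(\rho_1-\rho_0)=\pi(x)-\pi(x')$. Summing \eqref{eq:cs} for $\St_1$ along one path $P$ from $u$ to $v$ gives
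\[
\pi(u)-\pi(v)+3hs\ \ge\ \sum_{B\in\Omega_1}z_1(B)\big(|P\cap\delta(B)|-2\cdot\mathbf 1[\eta(B)\in P]\big).
\]
If $B$ does not separate $u$ from $v$, then $P$ crosses $\delta(B)$ an even number of times, and the coefficient of $z_1(B)$ is nonnegative. If $B$ separates them, the coefficient is at least $-1$, and it is at least $1$ unless $P$ contains $\eta(B)$. At most one of the three paths contains $\eta(B)$. Summing over the three paths gives $3(\pi(u)-\pi(v))+9hs\ge Z_1(e)$.

The reverse paths give the same inequality with $u$ and $v$ exchanged. Finally, $|\pi(u)-\pi(v)|=|\rho_1(e)-\rho_0(e)|$.
\end{proof}

\begin{lemma}[{\cite{bnw}}]\label{ldd}
Given an unweighted digraph on $N$ vertices and an integer $h$, a randomized near-linear time algorithm returns an ordered partition of the vertices with two properties. Any two vertices in the same part are joined in both directions by paths of the digraph with at most $h$ arcs. Each arc goes from a later part to an earlier part with probability $O(h^{-1}\log^2N+N^{-10})$.
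\end{lemma}

The parts are the strongly connected components left by the low-diameter decomposition of \cite{bnw}, in topological order. We take $h=\lambda^4$ and pad to $N=\tau^2$ vertices. The probability in Lemma~\ref{ldd} is then $\beta=O(\lambda^{-2})$.

For $r>0$ define the flattened noise $\phi_r(x)=c/(\mu+r+|x|)^2\le\phi(x)$. We write $\phi(J)$ and $\phi_r(J)$ for sums over the multiples of $\eps_*$ in an interval $J$.

\begin{lemma}\label{noise}
Let $J$ be an interval with length between $r$ and $6r$, and let $J'\subseteq J$ be an interval with length $|J'|\ge2\eps_*$. Then
\[
\phi_r(J')=\Theta(|J'|/r)\,\phi_r(J),\qquad \phi(J)=O(1+r/\mu)\,\phi_r(J),\qquad \phi(J)=O(r/\mu).
\]
\end{lemma}
\begin{proof}
The function $\phi_r$ varies by a constant factor on $J$, which gives the first bound. The third follows from $\phi=O(\eps_*/\mu)$. If $J$ has distance at least $r$ from zero, then $\phi=O(\phi_r)$ on $J$. Otherwise $\phi(J)=O(r/(\mu+r))$ and $\phi_r(J)=\Omega(r\mu/(\mu+r)^2)$. In both cases the second bound follows.
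\end{proof}

Along with its noise, give each edge of $G$ an independent uniform \emph{label} $\ell_e$ of $\lambda$ bits. A \emph{test} is a sum $X=\sum_eX_e$, where $X_e\in[0,1]$ is a fixed function of $(\xi_e,\ell_e)$.

Every test used below is determined by the following data: the set of plain edges; the values $y$ and $z$ and the family $\Omega$, without the sets $I(B)$; $\tO(1)$ colorings and ordered partitions of the vertices; and $\tO(1)$ further bits. So all these tests belong to a family of size $2^{\tO(n)}$ that can be fixed before the noise is drawn. By Chernoff's bound and a union bound, there is $A=\tO(n)$ such that, with probability at least $1-2^{-\lambda}$,
\begin{equation}\label{eq:tests}
\tfrac12\Ex X-A\ \le\ X\ \le\ 2\Ex X+A\qquad\text{for every test in the family.}
\end{equation}
Here $\Ex X$ is computed for a fixed test and unconditioned noise. The rejection in line~\ref{l:noise} at most doubles the failure probability. We count a failure of \eqref{eq:tests} as an error, and assume \eqref{eq:tests} from now on. Since it holds for all tests at once, it applies to the tests that the algorithm selects after seeing the noise.

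\subsection{The main proof}
\subsection*{Phase 1: Sessions}
Let $g_0=\tO(M/\tau)$ be the least power of two that is at least the initial number of tokens. Cut the run into $O(\lambda)$ \emph{epochs} at those times $2^j\Gamma/g_0$, $j\ge0$, that are smaller than $L$. Consider an epoch of duration $\sigma$. Let $g\le g_0$ be the least power of two that is at least the number of tokens at its start. By Lemma~\ref{scale},
\begin{equation}\label{eq:epoch}
g\sigma=\tO(\Gamma)=\tO(M\mu).
\end{equation}

A \textbf{session} of depth $i$ is a part of the run with a budget of $g_i=g/2^i$ augmentations and duration $\sigma_i=\sigma/2^i$. It ends as soon as one of its own budgets, or a budget of an ancestor, is used up. The epoch is the session of depth $0$. A session with $g_i>1$ is executed as a sequence of at most four sessions of depth $i+1$. A session with $g_i=1$ is a single search.

At each depth $i$, at most $2\cdot2^i$ sessions use up one of their own budgets, and every other session ends together with its parent. By induction there are at most $4\cdot2^i$ sessions of depth $i$.

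For a session of depth $i$, define
\[
\En=2g_i\sigma_i=\tO(M\mu/4^i),\qquad r_{\min}=\mu\tau/2^i .
\]
A state is \emph{reachable} if some run on the whole graph leads to it from the first state of the session, within the budgets of the session and its ancestors.

\subsection*{Phase 2: Working sets}
For a plain edge $e=(u,v)$, put $a(e)=y(u)+y(v)$ and
\[
\dist(e)=\big(|\tw(e)-a(e)|-Z(e)\big)_+ .
\]
This is the distance from $\tw(e)$ to the interval $[a(e)-Z(e),\,a(e)+Z(e)]$. In a run it changes at rate at most $2$.

Each session has a \textbf{working set} $H$ of plain edges. It also assigns to every plain edge a \textbf{radius} $r(e)\ge r_{\min}$, which is a power of two or $\infty$. Radii are stored only for the edges of $H$. The invariant is that, in every reachable state,
\begin{equation}\label{eq:inv}
\dist(e)\le r(e)/2\ \Longrightarrow\ e\in H\ \Longrightarrow\ \dist(e)\le 2r(e).
\end{equation}
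An epoch starts with all plain edges and infinite radii. Any other session starts with a copy of the working set and radii of its parent, for which \eqref{eq:inv} still holds.

A session then \emph{refines} its working set. Suppose that $r'\le r(e)/2$, and that in every reachable state $\dist(e)$ is within $r'/2$ of its value in the first state. Then we may set $r(e)\leftarrow r'$, and keep $e$ exactly when $\dist(e)\le r'$ in the first state. Such an edge is already in $H$, and \eqref{eq:inv} is preserved. The first refinement lowers every radius larger than $\hat r=\max\{4\sigma_i,r_{\min}\}$ to $\hat r$. It is valid because $\dist$ changes by at most $2\sigma_i$. Phase 3 describes the other refinements.

A session with $g_i=1$ applies Lemma~\ref{search}(a) to the subgraph formed by $H$, the $\tO(n)$ edges that are not plain, and the at most $n$ base edges. The other edges keep their status, and $f$ is adjusted accordingly. A cycle edge has $|\rho|\le Z$, so its $\dist$ is $O(\eps_*)$ and it belongs to this subgraph. The restriction is therefore a state.

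We claim that the search is a valid run on the whole graph. It is one up to the first moment when an omitted edge has $\bar\rho=0$. At that moment the state is reachable and the edge has $\dist=O(\eps_*)<r_{\min}/2$, contradicting \eqref{eq:inv}. So there is no such moment.

\subsection*{Phase 3: Springs}
In this phase and the next, $a$, $Z$ and $\dist$ refer to the first state of the session, unless another state is named. For each of $r=\hat r,\hat r/2,\dots,2r_{\min}$ in this order, we perform $\lambda$ rounds that try to halve the radius $r$. Put $s=r/(64h)$, and let $q$ be the least power of two with $q\ge4\En/s+6$. Our choice of $\eps_*$ ensures that $|w-\tw|\le s/16$ and $2\eps_*\le s/8$ for all $r\ge r_{\min}$. Also $q\le 2^\lambda$.

Let $E_r$ be the current set of plain edges with radius $r$ and $Z(e)\le s/4$. A round has three steps.
\begin{enumerate}
\item Color the vertices by a uniformly random $\chi$. A \textbf{spring} is a bichromatic edge $e\in E_r$ with $s\le|\tw(e)-a(e)|\le2s$. Orient the springs as in Lemma~\ref{rigid}, and divide them into $q$ groups by the value of $\ell_e\bmod q$.
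\item Choose $\lambda$ groups independently and uniformly, and apply Lemma~\ref{ldd} to each.
\item Refine to radius $r/2$ every bichromatic plain edge of radius $r$ whose ends lie in a common part in all $\lambda$ partitions.
\end{enumerate}
By \eqref{eq:inv} all springs are in $H$, so a round takes $\tO(|H|+n)$ time. The radii of all plain edges are determined by the $\tO(1)$ colorings and partitions of this session and its ancestors, together with their parameters. This is the description used for \eqref{eq:tests}.

\begin{lemma}\label{safe}
Except with probability $n^22^{-\lambda}$, all refinements made in a round are valid.
\end{lemma}
\begin{proof}
Say that a group \emph{links} $u$ and $v$ if it contains directed paths with at most $h$ arcs between them in both directions. If fewer than $q/2$ groups link them, then all chosen groups do so with probability at most $2^{-\lambda}$. So, except with the stated probability, the ends of every refined edge $e$ are linked by at least $q/2\ge2\En/s+3$ groups.

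In the first state, every spring has $|\rho|\le3s$ and $|\bar\rho|\ge s-s/4-s/16\ge s/2$. Let $\St_1$ be reachable. By Lemma~\ref{progress}(b), at most $2\En/s$ springs have a different status in $\St_1$. Hence three linking groups are untouched, and they supply the paths for Lemma~\ref{rigid}. We get $|a_1(e)-a(e)|\le3hs$ and $Z_1(e)\le9hs$. The first state is itself reachable, so also $Z(e)\le9hs$. Thus $\dist(e)$ changes by at most $12hs\le r/4$, as required.
\end{proof}

\subsection*{Phase 4: Counting the remaining edges}
For $e\in E_r$, let $\psi(e)$ be the $\phi_r$-mass of the noise values that put $\tw(e)$ within $3r$ of $a(e)$. Let $\Psi=\sum_{e\in E_r}\psi(e)\le m$. The sum includes the edges outside $H$.

\begin{lemma}\label{halve}
After the $\lambda$ rounds for radius $r$, the expected value of $\Psi$ is $\tO(qn)$.
\end{lemma}
\begin{proof}
Consider one round, and fix $\chi$ and one chosen group. For the analysis, give each edge the mass $\theta_e=\phi_r(\xi_e)/\phi(\xi_e)\le1$.

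A bichromatic edge $e\in E_r$ is a spring when $\tw(e)$ lies in one of two windows of length $s$, one on each side of $a(e)$. By \eqref{eq:cs}, it is matched in the upper window and unmatched in the lower one. So the two windows give the two opposite orientations. By Lemma~\ref{noise},
\[
\Ex\big[\theta_e\cdot\mathbf 1[\text{$e$ is in the group and $\tw(e)$ is in a given window}]\big]=\Theta\big(\psi(e)/(hq)\big).
\]
By \eqref{eq:tests}, the springs of the group therefore have total mass $O(\Psi/(hq)+A)$. Let $Y$ be the mass of those that point backwards in the partition. Over the randomness of Lemma~\ref{ldd}, the expectation of $Y$ is $O(\beta\Psi/(hq)+A)$.

Let $\Psi'$ be the sum of $\psi(e)$ over the bichromatic edges of $E_r$ whose ends lie in different parts. For each of these edges, one of the two windows makes it a backward spring. For a fixed ordered partition $Y$ is a test, so \eqref{eq:tests} gives $Y\ge\Omega(\Psi'/(hq))-A$. Hence the expectation of $\Psi'$ is $O(\beta\Psi+hqA)$.

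An edge stays in $E_r$ only if it is monochromatic, which has probability $1/2$, or if one of the $\lambda$ partitions separates it. So the expected new value of $\Psi$ is at most
\[
\Psi/2+O(\lambda\beta\Psi+\lambda hqA)\le\tfrac34\Psi+\tO(qn).
\]
Iterating this $\lambda$ times proves the lemma.
\end{proof}

\begin{lemma}\label{size}
After all refinements, the working set of a session of depth $i$ has expected size $\tO(M\tau/2^i+n)$.
\end{lemma}
\begin{proof}
The claim is trivial if $2^i\le\tau$, so assume $r_{\min}<\mu$. There are $O(\lambda)$ final radii, and we count the edges of $H$ with each radius $r$.

By \eqref{eq:cs}, an edge with $|\rho(e)|<Z(e)$ is a base, and there are at most $n$ of these. By \eqref{eq:inv}, every other edge of $H$ has $\tw(e)$ within $2r$ of one of the two endpoints $a(e)\pm Z(e)$.

\emph{Case 1: $r=r_{\min}$.} By Lemma~\ref{noise}, a given edge lands this close to an endpoint with probability $O(r_{\min}/\mu)$. By \eqref{eq:tests}, there are $O(Mr_{\min}/\mu+A)=\tO(M\tau/2^i+n)$ such edges.

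\emph{Case 2: $r>r_{\min}$ and $Z(e)\le s/4$.} These edges belong to $E_r$ and have $\tw(e)$ within $3r$ of $a(e)$. By Lemma~\ref{noise} and \eqref{eq:tests}, their number is $O((1+r/\mu)\Psi+A)$. By Lemma~\ref{halve}, its expectation is $\tO((1+r/\mu)qn)$.

\emph{Case 3: $r>r_{\min}$ and $Z(e)>s/4$.} Consider the upper endpoints; the lower ones are symmetric. For each plain edge in this case, take the window of points at distance between $s/8$ and $s/4$ below its upper endpoint. If $\tw(e)$ lies in this window, then $|\rho(e)|<Z(e)$. This happens for at most $n$ edges, so by \eqref{eq:tests} the probabilities of these windows sum to $O(n+A)$. By Lemma~\ref{noise} and $\phi_r\le\phi$, landing within $2r$ of the endpoint is at most $O(h(1+r/\mu))$ times as likely as landing in the window. Applying \eqref{eq:tests} again, we find $\tO((1+r/\mu)n)$ such edges.

In Cases 2 and 3 we have $r\le4\sigma_i\le2\En$, so $q=\tO(\En/r)$. The expected count in these cases is therefore
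\[
\tO\Big(n\En\Big(\frac1r+\frac1\mu\Big)\Big)=\tO\Big(\frac{n\En}{r_{\min}}\Big)
=\tO\Big(\frac{nM\mu/4^i}{\mu\tau/2^i}\Big)=\tO\Big(\frac{M\tau}{2^i}\Big),
\]
where the last step uses $n\le\tau^2$.
\end{proof}

\subsection*{Phase 5: The total time}
A session takes $\tO(|H'|+n)$ time to copy and refine the working set $H'$ of its parent, where $H'$ is the set of all plain edges for an epoch. If it is a single search, it takes a further $\tO(|H|+n)$ time. Each session has at most four children. By Lemma~\ref{size}, the expected cost of an epoch is
\[
\sum_{i=0}^{\log_2 g}2^i\cdot\tO\big(M\tau/2^i+n\big)=\tO(M\tau+ng)=\tO(M\tau),
\]
because $g=\tO(M/\tau)$ and $n\le\tau^2$. There are $O(\lambda)$ epochs.

An error occurs only if \eqref{eq:tests} fails, or if the exceptional event of Lemma~\ref{safe} occurs in one of the $\tO(M)$ rounds. For a large enough constant $C$ in the definition of $\lambda$, the total probability is at most $1/(10\lambda)$. This proves Lemma~\ref{bottleneck}, and with it Theorem~\ref{main}. \qed

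\begin{thebibliography}{99}
\bibitem{anstee} R.~P. Anstee. A polynomial algorithm for $b$-matchings: an alternative approach. \emph{Information Processing Letters}, 24, 1987.
\bibitem{bnw} A.~Bernstein, D.~Nanongkai, and C.~Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. In \emph{FOCS}, 2022.
\bibitem{ckl} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. \emph{Journal of the ACM}, 72(3), 2025.
\bibitem{dhz} R.~Duan, H.~He, and T.~Zhang. A scaling algorithm for weighted $f$-factors in general graphs. In \emph{ICALP}, 2020. arXiv:2003.07589.
\bibitem{dps} R.~Duan, S.~Pettie, and H.-H. Su. Scaling algorithms for weighted matching in general graphs. \emph{ACM Transactions on Algorithms}, 14(1), 2018.
\bibitem{gabow18} H.~N. Gabow. Data structures for weighted matching and extensions to $b$-matching and $f$-factors. \emph{ACM Transactions on Algorithms}, 14(3), 2018.
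\bibitem{gabow-blocking} H.~N. Gabow. Blocking trails for $f$-factors of multigraphs. \emph{Algorithmica}, 85, 2023.
\bibitem{gabow-scaling} H.~N. Gabow. A weight-scaling algorithm for $f$-factors of multigraphs. \emph{Algorithmica}, 85, 2023. arXiv:2010.01102.
\bibitem{gs} H.~N. Gabow and P.~Sankowski. Algebraic algorithms for $b$-matching, shortest undirected paths, and $f$-factors. In \emph{FOCS}, 2013.
\bibitem{gt91} H.~N. Gabow and R.~E. Tarjan. Faster scaling algorithms for general graph-matching problems. \emph{Journal of the ACM}, 38(4), 1991.
\bibitem{gt90} A.~V. Goldberg and R.~E. Tarjan. Finding minimum-cost circulations by successive approximation. \emph{Mathematics of Operations Research}, 15(3), 1990.
\bibitem{hp} D.~Huang and S.~Pettie. Approximate generalized matching: $f$-matchings and $f$-edge covers. \emph{Algorithmica}, 84, 2022.
\bibitem{kl} D.~R. Karger and M.~S. Levine. Fast augmenting paths by random sampling from residual graphs. \emph{SIAM Journal on Computing}, 44(2), 2015.
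\bibitem{kx} I.~Koutis and S.~C. Xu. Simple parallel and distributed algorithms for spectral graph sparsification. \emph{ACM Transactions on Parallel Computing}, 3(2), 2016.
\bibitem{ls} Y.~T. Lee and A.~Sidford. Path finding methods for linear programming. In \emph{FOCS}, 2014.
\bibitem{llz} G.~Z. Li, J.~Li, and J.~Zhang. Maximum cardinality matching in $n^{2+o(1)}$ time. arXiv:2610.40591, 2026.
\bibitem{li} J.~Li. Balancing weights, directed sparsification, and augmenting paths. arXiv:2604.14633, 2026.
\bibitem{openai} OpenAI. Almost-linear-time maximum-cardinality matching in general graphs. Preprint, \url{https://github.com/openai/math}, 2026.
\end{thebibliography}

\end{document}
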